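\documentclass[12pt,letterpaper]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\F}{{\mathbf F}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\ov}[1]{{\overline{#1}}}
\newcommand{\an}{{\mathrm{an}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\step}[1]{\medskip\noindent\framebox{\bf Step #1.}\hspace{5pt}}

\newtheorem*{thm}{Main Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{quest}{Question}

\begin{document}

\title{The average geometric rank of quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be any odd prime power, and let $A$ be an abelian variety over
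$\F_q(t)$ with rational $2$-torsion.  We show that the Mordell--Weil rank over
$\ov{\F}_q(t)$ of the quadratic twists of $A$ by square-free $D\in\F_q[t]$ is
bounded on average as $\deg D\to\infty$, with $q$ fixed.  The same holds for
any given moment once $q$ is large enough.  Moments of the explicit formula
control the order of vanishing of the $L$-function at each root of unity.
A descent over constant field extensions shows that a zero at a root of unity
of order $m$ occurs for a proportion $O(m^{-3}\log^3 2m)$ of the twists,
uniformly in $\deg D$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $q$ be an odd prime power and $A$ a non-zero abelian variety over
$\F_q(t)$.  For a square-free $D\in\F_q[t]$ of degree $n\ge1$, let $A_D$ be the
quadratic twist of $A$ by $D$.  Its \emph{geometric rank} is
$$
\rho(D):=\text{the rank of } A_D(\ov\F_q(t)).
$$
When $A$ is an elliptic curve, this is the part of the geometric Picard number
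of the associated surface that does not come from the zero section and the
fibres.  The $L$-function $L(A_D,s)$ is a polynomial in $q^{-s}$ with rational
coefficients.  Write $\mu_m(D)$ for its order of vanishing at a point where
$q^{1-s}$ is a primitive $m$-th root of unity, and set
$$
\rho_\an(D):=\sum_{m\ge1}\varphi(m)\mu_m(D).
$$
Over a global function field the rank is at most the analytic rank
(\cite{tate}, \cite{schneider}).  Applied over $\F_{q^k}(t)$, this gives
\begin{equation}\label{tate}
\rank A_D(\F_{q^k}(t))\le\sum_{m|k}\varphi(m)\mu_m(D),
\qquad\text{and so}\qquad \rho(D)\le\rho_\an(D).
\end{equation}
The degree of $L(A_D,s)$ is $2n\dim A+O(1)$, so $\rho(D)=O(n)$.  For
individual twists nothing better is true, as the construction of Tate and
Shafarevich \cite{ts} shows: if $q\equiv3\pmod 4$, $A$ is $y^2=x^3-x$ and
$D=t^{q^k+1}+1$, then $\rho(D)=2n-4$.  The Katz--Sarnak philosophy \cite{ks}
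suggests that such twists are rare and that $\rho(D)$ has bounded average.

Much is known about the rank over $\F_q(t)$ itself.  For the family of all
elliptic curves its average was bounded by Brumer \cite{brumer} and de Jong
\cite{dejong}.  For quadratic twists of an elliptic curve, Comeau-Lapointe
\cite{cl} obtains the bound $3/2$, and Park \cite{park} and Ellenberg--Landesman
\cite{el} study the Selmer groups.  For quadratic Dirichlet $L$-functions,
Koymans, Pagano and Shusterman \cite{kps}, and then Shen \cite{shen} for every
odd $q$, prove that central zeros occur with density zero.  When $n$ is fixed
and $q\to\infty$, monodromy methods control all the zeros at once
(\cite{katz}, \cite{kowalski}, \cite{cfj}).

For fixed $q$ these results do not bound the geometric rank.  About $n^2$ roots
of unity have degree $O(n)$ over $\Q$, and any of them could give a zero.  The
explicit formula bounds the average order of vanishing at each by a constant,
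and the sum of these bounds is worse than the degree of the $L$-function.  As
far as I know, not even the bound $o(n)$ for the average of $\rho(D)$ is in the
literature.  We prove boundedness for all $A$ with rational $2$-torsion.

Implied constants may depend on $q$, on $A$ and on the fixed parameters
$\kappa$, $k$, $\ell$ below.  They never depend on $n$ or $m$.

\begin{thm}
Let $q$ be odd, and suppose that $A[2]\subset A(\F_q(t))$.  Let $\kappa\ge1$,
and assume that $\kappa<3/2$ or that $q\ge2^{20\kappa^2}$.  Then, as $D$ runs
through the square-free polynomials of degree $n$ in $\F_q[t]$,
$$
\sum_D\rho(D)^\kappa\le\sum_D\rho_\an(D)^\kappa\ll\sum_D1 .
$$
In particular, the average geometric rank is bounded for every odd $q$.
\end{thm}

No assumption is made on the reduction, the monodromy or the endomorphisms of
$A$.  For elliptic curves we get the following.

\begin{cor}\label{cor:ell}
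Let $q$ be odd and let $e_1,e_2,e_3\in\F_q(t)$ be distinct.  The rank over
$\ov\F_q(t)$ of
$$
Dy^2=(x-e_1)(x-e_2)(x-e_3)
$$
has bounded average over the square-free $D$ of degree $n$.  If
$f(n)\to\infty$, this rank is at most $f(n)$ for a proportion $1-o(1)$ of
these $D$.
\end{cor}

The proof also locates the constant field over which the points appear.

\begin{cor}\label{cor:field}
Let $q$ and $A$ be as in the Main Theorem, and let $M\ge2$.  Outside a
proportion $O(M^{-2}\log^3M)$ of the square-free $D$ of degree $n$, we have
$\mu_m(D)=0$ for all $m>M$, and $A_D$ has the same rank over $\ov\F_q(t)$ as
over $\F_{q^{M!}}(t)$.
\end{cor}

Constant abelian varieties give a statement about hyperelliptic curves.

\begin{cor}\label{cor:jac}
Let $q$ be odd and let $B/\F_q$ be an abelian variety with
$B[2]\subset B(\F_q)$.  Let $J_D$ be the Jacobian of $y^2=D(t)$.  Then the rank
of $\Hom_{\ov\F_q}(J_D,B)$ has bounded average over the square-free $D$ of
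degree $n$.
\end{cor}

\begin{remark}
The proof has two parts.  The first bounds all moments of $\mu_m$ by raising
the explicit formula to a high power, as Wong \cite{wong} and Heath-Brown
\cite{hb2} do at the central point over $\Q$.  The second shows that $\mu_m$ is
rarely non-zero.  It uses a matrix of quadratic symbols of the kind introduced
by R\'edei for class groups and by Monsky for Selmer groups (see the appendix
to \cite{hb1}), here with entries in a quotient of the group ring of a constant
field extension.  The diagonal entries are built from spins in the sense of
Friedlander, Iwaniec, Mazur and Rubin \cite{fimr}; symbols and spins also govern
the Selmer groups in Smith's work \cite{smith}.  We never need the spins to be
equidistributed.  It is enough that they do not concentrate
(Lemma \ref{lem:spin}) and that they are nearly independent of the other
entries (Lemma \ref{lem:row}).  Lemma \ref{lem:kernel} adapts the method of
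linked indices of Heath-Brown \cite{hb1} and Fouvry--Kl\"uners \cite{fk}.
\end{remark}

We do not determine the limit of the average, and the following also remains
open.

\begin{quest}
Can the hypothesis on $A[2]$ be dropped?  Are all moments of $\rho(D)$ bounded
for every odd $q$?
\end{quest}

\section{Explicit formula}

Put $w=2\dim A$ and $V=A[2]$.  Let $\Delta$ be a monic square-free polynomial
divisible by all finite primes of bad reduction of $A$, and let $\HH_n$ be the
set of monic square-free polynomials of degree $n$ prime to $\Delta$.  Any
square-free polynomial is the product of a constant, a divisor of $\Delta$ and
an element of some $\HH_{n'}$.  The first two factors can be absorbed into $A$,
and this produces finitely many abelian varieties, each with rational
$2$-torsion and good reduction at the finite primes not dividing $\Delta$.
There are $\asymp q^n$ square-free polynomials of degree $n$.  So it suffices to
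prove our bounds for sums over $\HH_n$, normalized by $q^n$.

Let $D\in\HH_n$ with $n\ge1$, let $j:U\to\mathbf P^1$ be the inclusion of the
complement of $\infty$ and the zeros of $\Delta D$, and let $T$ be the $2$-adic
Tate module of $A_D$.  Inertia at a root of $D$ acts on $T$ by $-1$, so
$j_*(T\otimes\Q_2)$ has no $H^0$ or $H^2$ over $\ov\F_q$.  Hence
\begin{equation}\label{coh}
L(A_D,s)=\det\bigl(1-q^{1-s}F^{-1}\mid
H^1(\mathbf P^1_{\ov\F_q},j_*(T\otimes\Q_2))\bigr)
=\prod_\nu(1-e^{i\theta_\nu}q^{1-s}),
\end{equation}
where $F$ is the arithmetic Frobenius.  The $\theta_\nu$ are real by Deligne's
theorem \cite{deligne}, and there are $wn+O(1)$ of them by the
Grothendieck--Ogg--Shafarevich formula.  In the trace formula over $\F_{q^l}$
each point contributes at most $wq^{-l/2}$ in absolute value.  Thus $\infty$,
the zeros of $\Delta$ and the points of degree less than $l$ contribute $O(1)$,
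and
\begin{equation}\label{explicit}
\sum_\nu e^{il\theta_\nu}
=-l\sum_{\deg P=l,\ P\nmid\Delta}a_P\Bigl(\frac DP\Bigr)+O(1).
\end{equation}
Here $P$ runs over monic primes, $a_P$ does not depend on $D$, and
$|a_P|\le wq^{-l/2}$.

\begin{lem}\label{lem:moment}
For each integer $k\ge1$ we have $\sum_{D\in\HH_n}\mu_m(D)^{2k}\ll q^n$.
\end{lem}

\begin{proof}
We may assume $n\ge4k$.  Put $L=\lfloor n/2k\rfloor$.  The Fej\'er kernel
$\sum_{|l|<L}(1-|l|/L)e^{il\theta}$ is non-negative and equals $L$ at
$\theta=0$.  Sum it over $\theta=\theta_\nu-2\pi/m$ and use (\ref{explicit}).
This gives
$$
\mu_m(D)\le O(1)+\frac1L\sum_{\deg P<L}\beta_P\Bigl(\frac DP\Bigr),
$$
with real $\beta_P\ll(\deg P)q^{-\deg P/2}$ independent of $D$.  Extend the
$2k$-th moment of the $P$-sum to all monic $D$ of degree $n$, and expand it.
These $D$ are equidistributed modulo $P_1\cdots P_{2k}$, so a term vanishes
unless this product is a square.  The remaining terms contribute
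$\ll q^n(\sum_P\beta_P^2)^k\ll q^nL^{2k}$.
\end{proof}

\section{Moments of the geometric rank}

From now on we fix an integer $\ell\ge2$ such that
\begin{equation}\label{ell}
\ell=2\qquad\text{or}\qquad q\ge2^{5\ell^2}.
\end{equation}
The following estimate is proved in sections \ref{sec:descent} to
\ref{sec:proof}.

\begin{prop}\label{prop:rare}
For all $m,n\ge1$,
$$
\#\{D\in\HH_n:\mu_m(D)>0\}\ll q^n\Bigl(\frac{\log2m}{m}\Bigr)^{\ell+1}.
$$
\end{prop}

To deduce the Main Theorem, take $\ell=\lfloor2\kappa\rfloor$.  Then
(\ref{ell}) holds and $(\ell+1)/\kappa>2$.  Choose $k$ so large that
$a:=(\ell+1)(1/\kappa-1/2k)>2$.  The inequalities of Minkowski and H\"older,
with Lemma \ref{lem:moment} and Proposition \ref{prop:rare}, give
$$
\Bigl(q^{-n}\sum_{D\in\HH_n}\rho_\an(D)^\kappa\Bigr)^{1/\kappa}
\le\sum_m\varphi(m)\Bigl(q^{-n}\sum_{D\in\HH_n}\mu_m(D)^\kappa\Bigr)^{1/\kappa}
\ll\sum_m\varphi(m)\Bigl(\frac{\log2m}m\Bigr)^a\ll1 .
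$$
Together with (\ref{tate}), this proves the Main Theorem.

\section{Proof of the Corollaries}

Corollary \ref{cor:ell} is the case $\kappa=1$ combined with Markov's
inequality.  Corollary \ref{cor:jac} follows from the isomorphism
$B_D(\ov\F_q(t))\otimes\Q\cong\Hom_{\ov\F_q}(J_D,B)\otimes\Q$.

The first assertion of Corollary \ref{cor:field} follows by summing
Proposition \ref{prop:rare} over $m>M$, with $\ell=2$.  For the second, the
Kummer map embeds $A_D(\ov\F_q(t))\otimes\Q_2$ equivariantly in the cohomology
group in (\ref{coh}), and $F$ has finite order on the image.  If $\mu_m(D)=0$
for all $m>M$, this order divides $M!$. \qed

\section{Descent over the constant field}\label{sec:descent}

In this section we reduce Proposition \ref{prop:rare} to a statement about a
random determinant.  We may and do assume that $m$ is large in terms of $q$,
$A$ and $\ell$.  A quantity is \emph{negligible} if it is $O(m^{-\ell-1})$.

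Put $N=m$ if $m$ is odd and $N=m/2$ if $m$ is even.  Write $N=em_0$, where
$m_0$ is odd and $e$ is a power of $2$.  In $\F_2[X]$ the cyclotomic polynomial
$\Phi_m$ equals $\Phi_{m_0}^e$.  The involution $X\mapsto X^{-1}$, written with
a bar, permutes the irreducible factors of $\Phi_{m_0}$.  Multiplying together
the factors in each orbit, we get $\Phi_{m_0}=\psi_1\cdots\psi_{h_0}$, where the
$\psi_\nu$ have a common degree $f$ and $2^f>m_0$.  Define
$$
h=\max(1,\lfloor h_0/2\rfloor),\qquad e_1=\lceil e/2\rceil,\qquad
R=\F_2[X]/(\psi_1\cdots\psi_h)^{e_1},\qquad\delta=\dim_{\F_2}R=hfe_1 .
$$
The involution acts on $R$.  Note that
\begin{equation}\label{size}
\varphi(m)/6\le\delta\le N,\qquad\text{and}\qquad
\delta\le N/2\ \text{ unless }\ h=e_1=1,
\end{equation}
and that
\begin{equation}\label{either}
2^f>\sqrt m\qquad\text{or}\qquad e_1\ge\sqrt m/4 .
\end{equation}
For each $\nu\le h$ fix an irreducible factor $\lambda_\nu$ of $\psi_\nu$.  If
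$N'$ is a proper divisor of $N$, then each irreducible factor of $\Phi_{m_0}$
divides $X^{N'}-1$ at most $\lfloor e/2\rfloor$ times.  Therefore
\begin{equation}\label{period}
\sum_{b\bmod N}x_bX^{b}=0\ \text{ in $R$, whenever $x_b\in\F_2$ has period $N'$.}
\end{equation}

Let $\alpha\in\ov\F_q$ have degree $d$ over $\F_q$.  For $x\in\F_q(\alpha)$ let
$[x]\in\F_2$ be $1$ if $x$ is a non-square in $\F_q(\alpha)$, and $0$ otherwise.
Call $\alpha$, its minimal polynomial and its degree \emph{full} if $N|d$.  In
that case let $g_\alpha$ be the minimal polynomial of $\alpha$ over $\F_{q^N}$.
For full $\alpha,\beta$ that are not conjugate over $\F_q$, define elements of
$R$ by
$$
c(\alpha,\beta)=\sum_{b\bmod N}\bigl[g_{\beta^{q^b}}(\alpha)\bigr]X^b,
\qquad
c(\alpha)=\sum_{j=1}^{d-1}\bigl[\alpha-\alpha^{q^j}\bigr]X^j .
$$
For conjugate $\alpha,\beta$ put $c(\alpha,\beta)=0$.  By quadratic reciprocity
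in $\F_{q^N}[t]$, the symbols $[g_{\beta^{q^b}}(\alpha)]$ and
$[g_{\alpha^{q^{-b}}}(\beta)]$ differ by a constant independent of $b$.  So
(\ref{period}) gives
\begin{equation}\label{herm}
c(\beta,\alpha)=\ov{c(\alpha,\beta)} .
\end{equation}

As $A[2]$ is rational, the Galois group acts on $A[4]$ by $1+2\gamma$, where
$\gamma$ is a homomorphism to the additive group $\End V$, unramified at the
finite primes $P\nmid\Delta$.  Write $\gamma(P)$ for its value at a Frobenius
element of $P$.

Let $P_1,\dots,P_r$ be the full prime factors of $D\in\HH_n$, of degrees
$d_1\le\dots\le d_r$, and choose a root $\alpha_i$ of each.  Put
$c_{ii}=c(\alpha_i)$, $c_{ij}=c(\alpha_i,\alpha_j)$ for $i\ne j$, and
\begin{equation}\label{Ki}
K_i=\gamma(P_i)+[D'(\alpha_i)]+(m+1)d_i/N\ \in\End V,
\end{equation}
where the last two terms are scalars in $\F_2$.  Define an endomorphism of
$R^r\otimes V$ by
$$
M=(c_{ij})\otimes1+\bigoplus_iK_i .
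$$
If $r=0$, then $\det M=1$.

\begin{lem}\label{lem:descent}
If $\mu_m(D)>0$, then $\det M=0$ in $R$.
\end{lem}

\begin{proof}
Let $\pi$ be the geometric fundamental group of $U$.  Lift $F$ to the
arithmetic fundamental group, and let $\tau$ be the action of the latter on $T$.
The group $Z^1$ of continuous cocycles $\pi\to T$ is a free $\Z_2$-module of
finite rank, because cocycles factor through the maximal pro-$2$ quotient of
$\pi$, which is finitely generated.  Frobenius acts on it by
$(Fz)(x)=\tau(F)z(F^{-1}xF)$, and $Z^1/2Z^1$ embeds in $\Hom(\pi,V)$.

The cohomology group in (\ref{coh}) is a subquotient of $Z^1\otimes\Q_2$, so
$\Phi_m$ divides the characteristic polynomial of $F$ on $Z^1$.  The kernel of
$\Phi_m(F)$ is saturated in $Z^1$.  It is a module over $\Z_2[X]/\Phi_m$, which
is a product of discrete valuation rings, and it is free and non-zero over each
factor.  Take a basis vector in each factor and add them.  We get a cocycle $z$
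with $\Phi_m(F)z=0$ whose reduction in $\Hom(\pi,V)$ has annihilator exactly
$(\Phi_{m_0}^e)$ in $\F_2[F]$.

We have $F^Nz=(-1)^{m+1}z$.  The fundamental group of $U$ over $\F_{q^N}$ is
$\Pi=\pi\rtimes\ov{\langle F^N\rangle}$.  Let $\tau'$ be the twist of
$\tau|_\Pi$ by the character of $\Pi/\pi$ sending $F^N$ to $(-1)^{m+1}$.  Then
$z(F^NxF^{-N})=\tau'(F^N)z(x)$, so $z$ extends to a $\tau'$-cocycle on $\Pi$
with $z(F^N)=0$.  Its reduction $\tilde z:\Pi\to V$ is a homomorphism.  By Kummer
theory,
$$
\tilde z=\sum_gv_g\chi_g\qquad(v_g\in V),
$$
where $g$ runs through one non-square of $\F_{q^N}$ and the monic prime factors
of $\Delta D$ in $\F_{q^N}[t]$, and $\chi_g:\Pi\to\F_2$ is the character
attached to $\sqrt g$.  Write $v_{i,a}$ for the coefficient belonging to
$g=g_{\alpha_i^{q^a}}$, and put
$$
v_i=\sum_{a\bmod N}X^{-a}v_{i,a}\ \in\ \F_2[X]/(X^N-1)\otimes V .
$$
Frobenius acts on $v_i$ as multiplication by $X^{\pm1}$.  Any other prime
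$Q|\Delta D$ splits over $\F_{q^N}$ into $N'=\gcd(N,\deg Q)<N$ factors, since
$N>\deg\Delta$.  The corresponding part of $\tilde z|_\pi$ is killed by
$F^{N'}-1$.  In view of the annihilator of $\tilde z|_\pi$, no irreducible
factor of $\Phi_{m_0}$ divides all the $v_i$.  Thus $r\ge1$, and $v=(v_i)$ is
non-zero modulo every maximal ideal of $R$.

Now fix $i$ and $a$, put $\alpha=\alpha_i^{q^a}$, and consider the place
$g_\alpha$ of $\F_{q^N}(t)$.  Its completion is $\F_{q^{d_i}}((t-\alpha))$.  Let
$\iota$ generate tame inertia, and let $\sigma$ be a Frobenius element fixing
$\sqrt{t-\alpha}$.  The homomorphism $(z,\tau'):\Pi\to T\rtimes GL(T)$ has pro-$2$
image, and it sends $\iota$ to the involution $(z(\iota),-1)$.  The relation
$\sigma\iota\sigma^{-1}=\iota^{q^{d_i}}$ shows that the images of $\sigma$ and
$\iota$ commute, that is,
$$
2z(\sigma)=(1-\tau'(\sigma))z(\iota).
$$
By (\ref{Ki}) we have $\tau'(\sigma)\equiv1+2K_i\pmod4$.  Hence
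$\tilde z(\sigma)=K_i\tilde z(\iota)=K_iv_{i,a}$.  On the other hand,
$\chi_g(\sigma)=[g(\alpha)]$ for $g\ne g_\alpha$, and
$\chi_{g_\alpha}(\sigma)=[g_\alpha'(\alpha)]$.

Multiply the equation $\sum_gv_g\chi_g(\sigma)=K_iv_{i,a}$ by $X^{-a}$ and sum
over $a$.  The factors of $P_j$ contribute $c_{ij}v_j$.  The contribution of the
constant, and that of each of the other primes $Q$, is periodic in $a$ with a
period properly dividing $N$, so it vanishes in $R\otimes V$ by (\ref{period}).
We obtain $Mv=0$.  Then $\det M$ kills the coordinates of $v$, and these
generate the unit ideal of $R$.
\end{proof}

The \emph{type} of $D$ is the partition of $n$ formed by the degrees of its prime
factors.  A type with $k_d$ parts equal to $d$ has \emph{weight}
$\prod_d(d^{k_d}k_d!)^{-1}$.  This is the probability that a random permutation
of $n$ letters has that cycle type.  Put
$$
u=\lceil\log^3m\rceil .
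$$
Call a type with full parts $d_1\le\dots\le d_r$ \emph{regular} if
\begin{enumerate}
\item[(a)] $d_i\ge i\,m^{2\ell+8}$ for all $i>\ell$; and
\item[(b)] if $r>u+\ell$, then $r\le n^{1/6}$ and some part that is not full is
at least $n^{1/2}$.
\end{enumerate}

\begin{lem}\label{lem:type}
The irregular types have total weight $\ll(m^{-1}\log m)^{\ell+1}$.
\end{lem}

\begin{proof}
For a set $I$ of positive integers, the expected number of sets of $i$ cycles
with lengths in $I$ is at most $(\sum_{d\in I}1/d)^i/i!$.  So (a) fails with
probability at most
$$
\sum_{i>\ell}\frac1{i!}\Bigl(\frac{1+\log(im^{2\ell+8})}N\Bigr)^i
\ll\Bigl(\frac{\log m}m\Bigr)^{\ell+1}.
$$
If $n\le\exp(m)$, then $r\ge u$ has probability at most $3^u/u!$, which is
negligible.

Suppose that $n>\exp(m)$.  There are more than $n^{1/6}$ cycles with probability
$\ll n^{-1/6}\log n$.  The probability that the full parts add up to $jN$ is at
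most the coefficient of $Y^j$ in $(1-Y)^{-1/N}$, which is at most $j^{1/N-1}$.
So the other parts add up to less than $n^{2/3}$ with probability
$\ll n^{2/3}(n/N)^{1/N-1}\ll n^{-1/4}$.  Outside these two negligible events,
(b) holds.
\end{proof}

Fix a type.  For each part $d$, choose an element of $\ov\F_q$ of degree $d$,
uniformly and independently.  Let $D$ be the product of their minimal
polynomials, and let $\alpha_1,\dots,\alpha_r$ be the full elements.

\begin{prop}\label{prop:det}
Uniformly over all regular types, the probability that $D\in\HH_n$ and
$\det M=0$ is negligible.
\end{prop}

There are at most $q^d/d$ primes of degree $d$.  So by Lemma \ref{lem:descent},
the number of $D\in\HH_n$ of a given type with $\mu_m(D)>0$ is at most $q^n$
times the weight of the type times this probability.  The weights add up to $1$.
Thus Proposition \ref{prop:rare} follows from Lemma \ref{lem:type} and
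Proposition \ref{prop:det}.

\section{Character sums and zeros of polynomials}

In this section $\alpha$ is a uniformly random element of degree $d$ over
$\F_q$.  Suppose that $G\in\F_{q^d}[t]$ has a simple root in $\ov\F_q$.  Weil's
bound \cite[Theorem 5.41]{ln} says that the sum of the quadratic character of
$G(x)$ over $x\in\F_{q^d}$ has absolute value at most $(\deg G)q^{d/2}$.  Only
$O(q^{d/2})$ elements of $\F_{q^d}$ have degree less than $d$, so
\begin{equation}\label{weil}
\E\,(-1)^{[G(\alpha)]}\ll(\deg G)\,q^{-d/2}.
\end{equation}

\begin{lem}\label{lem:weil}
Let $d$ be full.
\begin{enumerate}
\item[(i)] Let $\beta_1,\dots,\beta_l$ be fixed, full and pairwise
non-conjugate, with degrees adding up to $B$.  For any $S\subset R^l$,
$$
\Prob\bigl((c(\alpha,\beta_j))_j\in S\bigr)
=\frac{|S|}{|R|^l}+O\bigl(Bq^{-d/2}|S|^{1/2}\bigr).
$$
\item[(ii)] Let $\beta$ be uniformly random of full degree $d'\le d$,
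independent of $\alpha$.  For any non-trivial additive character $\psi$ of $R$
and any functions $a,b$ bounded by $1$,
$$
\E\,a(\alpha)b(\beta)\psi(c(\alpha,\beta))\ll q^{-d'/5}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Unless $\alpha$ is conjugate to some $\beta_j$, which has probability
$O(Bq^{-d})$, a non-trivial character of $R^l$ takes the value
$(-1)^{[G(\alpha)]}$ at $(c(\alpha,\beta_j))_j$.  Here $G$ is a non-empty product
of distinct polynomials $g_{\beta_j^{q^b}}$.  So its mean is $O(Bq^{-d/2})$ by
(\ref{weil}).  By Parseval, the absolute values of the Fourier coefficients of
$1_S$ add up to at most $|S|^{1/2}$.  This proves (i).

For (ii), apply Cauchy's inequality in $\alpha$.  With $\beta'$ an independent
copy of $\beta$, the square of the mean is at most
$$
\E_{\beta,\beta'}\bigl|\E_\alpha\psi(c(\alpha,\beta)+c(\alpha,\beta'))\bigr|
\ll d'q^{-d'}+d'q^{-d/2}. \qedhere
$$
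\end{proof}

\begin{lem}\label{lem:spin}
Let $d$ be full, and let $\Psi$ be a divisor of
$(\psi_1\cdots\psi_h)^{e_1}$ of degree $b$.  Then $c(\alpha)$ lies in any given
class modulo $\Psi$ with probability $\ll(2/3)^{b/8}$.
\end{lem}

\begin{proof}
We may assume $b\ge8$.  Put $a=\lfloor b/8\rfloor$ and
$J=\lfloor d/2\rfloor-a$, so that $2a\le J<d/2$.  The spins
$s_j=[\alpha-\alpha^{q^j}]$ satisfy $s_{d-j}=s_j+[-1]$.  There are $2^a$
possibilities for the $s_j$ with $J<j\le d/2$.  For each of them, the given
congruence prescribes
$$
\sum_{j=1}^Js_j(X^j+X^{-j})\pmod\Psi .
$$
This is an affine system in $s_1,\dots,s_J$.  Its rank is at least $2a$, because
$4a<b$ makes the $X^j+X^{-j}$ with $j\le2a$ independent modulo $\Psi$.

A non-empty product of distinct polynomials $t-t^{q^j}$ with $j\le J$ has degree
at most $2q^J$.  It also has a simple root, namely any element whose degree is
the largest $j$ that occurs.  By (\ref{weil}), the system holds with probability
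at most $2^{-2a}+O(q^{-a})$.  Multiply by $2^a$ and use $q\ge3$.
\end{proof}

Valuations at $\lambda=\lambda_\nu$ are computed by lifting from $R$ to the
completion $\mathcal O$ of $\F_2[X]$ at $\lambda$.  Those less than $e_1$ do not
depend on the lift.  We shall use the following fact.
\begin{itemize}
\item[$(*)$] Suppose that a polynomial over $\mathcal O$ in one variable has
degree at most $B$ and a coefficient of valuation at most $v$.  Then the points
of $\mathcal O$ where its valuation exceeds $v+B(i-1)$ lie in at most $B$
classes modulo $\lambda^i$.
\end{itemize}
Indeed, Lagrange interpolation at $B+1$ incongruent such points would give every
coefficient a valuation greater than $v$.

Call $x\in R$ \emph{good} if, for each $K\in\End V$, the element $\det(x+K)$ has
valuation less than $e_1/4w$ at half or more of $\lambda_1,\dots,\lambda_h$.

\begin{lem}\label{lem:good}
If $d$ is full, then $c(\alpha)$ is good except with negligible probability.
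\end{lem}

\begin{proof}
Fix $K$ and a set of more than $h/2$ of the $\lambda_\nu$, and suppose that the
valuation is at least $e_1/4w$ at each of them.  Apply $(*)$ with $v=0$, $B=w$
and $i=\lceil e_1/4w^2\rceil$.  It confines $c(\alpha)$ to $w^h$ classes modulo a
polynomial of degree at least $\delta/16w^2$.  By Lemma \ref{lem:spin}, the total
probability is $\ll(2w)^h(2/3)^{\delta/128w^2}$.  By (\ref{either}) we have
$h\ll\delta/\log m$, so this is negligible by (\ref{size}).
\end{proof}

\begin{lem}\label{lem:poly}
Let $G\in R[Y_1,\dots,Y_l,Y_1',\dots,Y_l']$ have degree at most $B$, where
$1\le B\le\log^4m$.  Suppose that at half or more of the $\lambda_\nu$, some
coefficient of $G$ has valuation less than $e_1/4$.  Then for uniformly random
$c\in R^l$,
$$
\Prob\bigl(G(c,\ov c)=0\bigr)\le\exp(-\sqrt m).
$$
If $h=e_1=1$, this probability is also at most $B^22^{-\delta/2}$.
\end{lem}

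\begin{proof}
Let $R^+$ be the image of $\F_2[X+X^{-1}]$ in $R$.  Then $R=R^++XR^+$, so we may
write $c=x+Xy$ with $x,y$ uniform in $(R^+)^l$.  The $\lambda_\nu$ lie over
distinct primes of $\F_2[X+X^{-1}]$, so the reductions of $(x,y)$ modulo the
$\lambda_\nu^{e_1}$ are independent.  A non-zero polynomial in $X+X^{-1}$ that is
divisible by $\lambda_\nu^i$ is divisible by $\psi_\nu^i$, and so has degree at
least $fi/2$.  Hence for $i\le e_1$, a uniform element of $R^+$ lies in a given
class modulo $\lambda_\nu^i$ with probability at most $2^{-fi/2}$.

Let $\lambda$ be one of the primes in the hypothesis, and put
$G_1(x,y)=G(x+Xy,x+X^{-1}y)$.  The inverse substitution has denominator
$X-X^{-1}$.  This is a unit unless $m_0=1$, in which case its valuation is $2$
and $e_1=m/4$.  Thus $G_1$ has a coefficient of valuation at most $e_1/2$.

Among the monomials of $G_1$ whose coefficients have least valuation, choose one
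of largest degree.  Fix arbitrarily all the variables that do not occur in it.
This does not change the valuation of its coefficient.  Put
$i=\lceil e_1/2B^2\rceil$, and substitute the remaining variables, at most $B$ in
number, one at a time.  By $(*)$, each substitution raises the least valuation of
a coefficient by at most $B(i-1)$, except with probability $B2^{-fi/2}$.  Since
$e_1/2+B^2(i-1)<e_1$, we conclude that
$$
\Prob\bigl(G(c,\ov c)\equiv0\bmod\lambda^{e_1}\bigr)\le B^22^{-fi/2}.
$$
This gives the second assertion.  By (\ref{either}) the right side is at most
$2^{-fi/4}$.  Multiplying over at least $h/2$ primes gives $2^{-\delta/16B^2}$,
which is at most $\exp(-\sqrt m)$ by (\ref{size}).
\end{proof}

\section{Proof of Proposition \ref{prop:det}}\label{sec:proof}

Fix a regular type.  We first compare the last rows of $(c_{ij})$ with uniformly
random rows.  We then show that $\det M$ is a non-degenerate polynomial in these
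rows, so that Lemma \ref{lem:poly} applies.  Distances between probability laws
are in total variation.

\step{I} We separate a row from its diagonal entry.

\begin{lem}\label{lem:row}
Let $i>\ell$.  If the row $(c_{ij})_{j<i}$ is replaced by an independent uniform
element of $R^{i-1}$, then the joint law of $\alpha_1,\dots,\alpha_{i-1}$,
$c_{ii}$ and this row changes by $O(m^{-\ell-2})$.
\end{lem}

\begin{proof}
Write $a=(\alpha_1,\dots,\alpha_{i-1})$, and let $Y(a,\alpha_i)$ be the row.
Given an event $\mathcal E$ and $x\in R$, put
$$
\phi_x(a,Y)=1_{\mathcal E}(a,x,Y)-|R|^{1-i}\sum_{Y'}1_{\mathcal E}(a,x,Y').
$$
We must bound the mean of $\phi_{c(\alpha_i)}(a,Y(a,\alpha_i))$.  Let
$a^1,\dots,a^Z$ be independent copies of $a$, where $Z=m^{2\ell+6}$.  Since
$c(\alpha_i)$ does not depend on $a$, the mean is at most
\begin{equation}\label{max}
\E\max_{x\in R}\Bigl|\frac1Z\sum_{\nu=1}^Z\phi_x(a^\nu,Y(a^\nu,\alpha_i))\Bigr|
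\end{equation}
in absolute value.  The $Z(i-1)$ coordinates of the $a^\nu$ are pairwise
non-conjugate except with probability $\ll Z^2\sum_jjd_jq^{-d_j}\ll2^{-N}$, by
(a).  Fix such $a^\nu$.  By Lemma \ref{lem:weil}(i), the $Z$ rows
$Y(a^\nu,\alpha_i)$ are jointly uniform up to an error
$\ll Zid_i\,2^{Zim/2}q^{-d_i/2}$.  By (a) this is $O(2^{-N})$ as well.

For independent uniform rows, the sum in (\ref{max}) has independent terms of
mean zero, bounded by $1$.  As $|R|\le2^m$, Hoeffding's inequality bounds the
expected maximum by $O(\sqrt{m/Z})$.
\end{proof}

Apply the Lemma for $i=r,r-1,\dots$ in turn.  We see that up to $u$ final rows,
all of index greater than $\ell$, can be made independent and uniform at
negligible cost.  The corresponding columns are given by (\ref{herm}).

\step{II} Suppose that $r\le2$.  The case $r=0$ is trivial, and $r=1$ follows
from Lemma \ref{lem:good}.  If $r=2$, then
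$$
\det M=\det\bigl((c_{11}+K_1)(c_{22}+K_2)-c_{21}\ov{c}_{21}\bigr).
$$
There are $O(1)$ choices for $K_1,K_2$, so we may treat them as constants.  Let
$p$ be the probability that $c_{11}$ is good and this determinant vanishes.  By
Cauchy's inequality, $p^2$ is at most the probability that this happens for both
$(\alpha_1,\alpha_2)$ and $(\alpha_1',\alpha_2)$, where $\alpha_1'$ is an
independent copy of $\alpha_1$.  The chance that $\alpha_1,\alpha_1'$ are
conjugate is exponentially small in $N$.

Fix non-conjugate $\alpha_1,\alpha_1'$ with $c(\alpha_1')$ good.  Put
$c=c(\alpha_2,\alpha_1)$ and $c'=c(\alpha_2,\alpha_1')$.  On the event in
question, the polynomials
$$
\det\bigl((c(\alpha_1)+K_1)(x+K_2)-c\ov c\bigr),\qquad
\det\bigl((c(\alpha_1')+K_1)(x+K_2)-c'\ov{c'}\bigr)
$$
in $x$ have the common root $c_{22}$.  So their Sylvester resultant, formed in
degree $w$, is zero.  This resultant is a polynomial of degree at most $4w^2$ in
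$c,\ov c,c',\ov{c'}$, and its coefficient at $(c\ov c)^{w^2}$ is
$\det(c(\alpha_1')+K_1)^w$.  By Lemma \ref{lem:poly} it vanishes on a subset of
$R^2$ of density $\vartheta\le\exp(-\sqrt m)$.  By Lemma \ref{lem:weil}(i), the
pair $(c,c')$ lies in this subset with probability at most
$$
\vartheta+O\bigl(N3^{-N/2}2^\delta\vartheta^{1/2}\bigr).
$$
If $\delta\le N/2$, the error is exponentially small in $N$.  Otherwise
$h=e_1=1$ by (\ref{size}), so $\vartheta\ll2^{-\delta/2}$.  The error is then
$\ll N(2^{3/4}/\sqrt3)^N$, which is again exponentially small.  Hence $p$ is
negligible.

\step{III} Suppose that $3\le r\le u+\ell$.  We bound the probability that
$\det M=0$ for \emph{some} choice of $K_1,\dots,K_r\in\End V$.  This event depends
only on the $c_{ij}$.

By Step I we may take the rows of index $i>\ell$ to be independent and uniform.
If $\ell>2$, we may do the same with the remaining rows.  Indeed, fix values for
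the $c_{ii}$ with $i\le\ell$, and a non-trivial character of the $c_{ij}$ with
$j<i\le\ell$.  The product of this character and the indicator of these values
has mean $O(q^{-N/5})$, by Lemma \ref{lem:weil}(ii) with all but two of the
$\alpha_i$ held fixed.  Summing over the values and the characters gives a
distance $\ll2^{N\ell(\ell+1)/2}q^{-N/5}\le2^{-N}$, by (\ref{ell}).

Now fix the $K_i$, the diagonal entries and $c_{21}$.  By Lemma \ref{lem:good} we
may assume that $c_{22}$ is good.  Regard $\det M$ as a polynomial of degree at
most $wr$ in the other $c_{ij}$, with $c_{ij}$ and $c_{ji}$ as separate
variables.  If $r=3$, the coefficient of $(c_{13}c_{31})^w$ is
$\det(c_{22}+K_2)$.  If $r\ge4$, let $\varpi$ be the cycle
$(1\;3\;2\;4\;5\cdots r)$, in which $1$ and $2$ are not adjacent.  Then the
coefficient of $\prod_ic_{i,\varpi(i)}^w$ is $1$.  In both cases
Lemma \ref{lem:poly} applies.  Summing over the $K_i$ gives
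$2^{w^2r}\exp(-\sqrt m)$, which is negligible.

\step{IV} From now on $r>u+\ell$.  There may now be too many choices of the $K_i$
to sum over, so we use the large prime provided by (b).

Let $Q$ be the factor of $D$ corresponding to a part that is not full and is at
least $n^{1/2}$.  Fix all the other factors, with the $P_i$ distinct.  Then
$[D'(\alpha_i)]$ is $[Q(\alpha_i)]$ plus a constant.  By quadratic reciprocity and
(\ref{weil}), the vector $([Q(\alpha_i)])_{i\le r}$ is uniform in $\F_2^r$ up to
an error $O(2^rnq^{-\sqrt n/2})$.  This is negligible, since $r\le n^{1/6}$ and
$n\ge m$.  So it suffices to bound the probability that $\det M=0$ when
\begin{equation}\label{bits}
K_i=\gamma(P_i)+b_i,
\end{equation}
where the $b_i\in\F_2$ are uniform and independent of each other and of the
$\alpha_j$.

By Kummer theory, $\gamma(P_i)$ is determined by $d_i$ and the symbols
$[P(\alpha_i)]$ for the primes $P|\Delta$.  By (\ref{weil}), each pattern of these
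symbols has probability $\gg1$.  So after conditioning on these symbols and on the
$b_i$, the $K_i$ are constants, and
\begin{equation}\label{cond}
\text{the $\alpha_i$ are independent, each with density $O(1)$ relative to the
uniform law.}
\end{equation}
Lemma \ref{lem:weil}(ii) remains true for such laws.  We use this conditioning in
Steps V and VI only.

\step{V} We show that kernel vectors are spread out.  Put
$y=\lceil\log^2m\rceil$.  Fix $\lambda=\lambda_\nu$, and let
$\F=\F_2[X]/\lambda$.

\begin{lem}\label{lem:kernel}
Assume {\rm(\ref{cond})}.  Fix sets $I'\subset I\subset\{\ell+1,\dots,r\}$ with
$|I'|=y$, an $\F$-vector space $W$ of dimension $O(1)$, and $B_i\in\End W$ for
$i\in I$.  Let $C$ be $(c_{ij})_{i,j\in I}$ modulo $\lambda$, or its transpose.
Let $S\subset\F^I$ be spanned by the vectors $(\theta(v_i))_{i\in I}$, where
$\theta\in W^*$ and $v$ lies in the kernel of $M'=C\otimes1+\bigoplus B_i$.  Then
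with probability $1-O(2^{-y/2})$, no non-zero vector of $S$ vanishes on $I'$.
\end{lem}

\begin{proof}
Replace $(W,B_i)$ by the direct sum of $\dim W$ copies of itself, and let
$\omega=O(1)$ be the new dimension.  Each vector of the original $S$ now has the
form $(\theta(v_i))_i$ for a single $\theta$ and a single kernel vector $v$.  Call
$v\in W^I$ \emph{deficient} if some $(\theta(v_i))_i$ is non-zero and vanishes on
$I'$.  The expected number of deficient kernel vectors is
\begin{equation}\label{first}
\sum_{v\text{ deficient}}\E_\xi\,\E_\alpha(-1)^{\Tr\langle\xi,M'v\rangle},
\end{equation}
where $\xi$ is uniform in $(W^*)^I$ and $\Tr$ is the trace from $\F$ to $\F_2$.

By (\ref{herm}), the terms of $\langle\xi,M'v\rangle$ that involve both $\alpha_i$
and $\alpha_j$ give the character
$$
c\mapsto(-1)^{\Tr(c\langle\xi_i,v_j\rangle+\ov c\langle\xi_j,v_i\rangle)}
$$
of $R$, evaluated at $c_{ij}$ (or at $c_{ji}$, for the transpose).  Say that $i$
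and $j$ are \emph{linked} if this character is non-trivial.  Given $v$ and
$\xi_j$, at most one value of $\langle\xi_i,v_j\rangle$ leaves them unlinked.

Let $I_J=\{i\in I:i>J\}$, and suppose that the $v_i$ with $i\in I_J$ span a space
of dimension $a$.  Choose $a$ indices giving a basis, and fix the $\xi_j$ at these
indices.  The other indices of $I_J$ are then unlinked to all of them
independently, each with probability at most $|\F|^{-a}$.  Hence
\begin{equation}\label{unlinked}
\Prob_\xi(\text{$I_J$ contains no linked pair})\le|\F|^{-a(|I_J|-a)}.
\end{equation}

If there is a linked pair, let $J$ be the largest index that is the smaller
member of one.  Then $I_J$ has no linked pair, and the inner mean in
(\ref{first}) is $O(q^{-d_J/5})$ by Lemma \ref{lem:weil}(ii).  For given $J$ and
$a$ there are at most $|\F|^{\omega J+a(|I_J|+\omega)}$ vectors $v$.  By
(\ref{unlinked}), condition (a) and $|\F|\le2^m$, these terms contribute
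$$
\ll\sum_{J>\ell}q^{-d_J/5}|\F|^{\omega J+2\omega^2}\ll2^{-m}.
$$

If there is no linked pair, bound the inner mean by $1$ and use (\ref{unlinked})
with $J=\ell$.  A deficient $v$ whose components span a space of dimension $a$ can
be written as $\sum_{\nu\le a}x_\nu\otimes z_\nu$, with $x_\nu\in\F^I$,
$z_\nu\in W$ and $x_1$ vanishing on $I'$.  So there are at most
$|\F|^{a(|I|+\omega)-y}$ such $v$, and these terms contribute
$\ll|\F|^{2\omega^2-y}\le2^{-y/2}$.
\end{proof}

\step{VI} Put $r'=r-u$, and let $M_0$ be the part of $M$ with indices
$i,j\le r'$.  It depends only on $\alpha_1,\dots,\alpha_{r'}$ and the $b_i$.

\begin{lem}\label{lem:complete}
Except with negligible probability, the following holds for each
$\lambda=\lambda_\nu$.  There is an $r'\times r'$ matrix $H$ over $\ov\F$, of rank
at most $u$, such that $(M_0\bmod\lambda)+H\otimes1$ is invertible.
\end{lem}

\begin{proof}
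Condition as in Step IV.  Call $K\in\End V$ \emph{frequent} if $K_i=K$ for at
least $y$ indices $\ell<i\le r'$, and let $I$ be the set of indices in this range
with $K_i$ frequent.  Then $r'-|I|\le\ell+2^{w^2}y$.

It suffices to find a matrix $H_I$ of rank at most $wy$ that works for the part of
$M_0$ indexed by $I$.  For then we take $H$ to be $H_I$ on $I$ and $x$ times the
identity on the other indices.  The determinant of $M_0+H\otimes1$ is a polynomial
in $x$ with non-zero leading coefficient, so some $x\in\ov\F$ works.  Moreover
$\rank H\le wy+\ell+2^{w^2}y\le u$.

Let $\F'$ be the extension of $\F$ of degree $w!$.  The composition factors $V'$
of $V\otimes\F'$ under the frequent $K$ are absolutely irreducible.  The
determinant to be made non-zero is the product over these $V'$ of
$\det(M'+H_I\otimes1)$, where $M'$ is the map induced on $(V')^I$.  The matrices of
rank at most $wy$ form an irreducible variety, so we may treat each $V'$
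separately.

Apply Lemma \ref{lem:kernel} to $M'$ and to its transpose, viewing $V'$ and its
dual as $\F$-spaces.  Do this once for each frequent $K$, taking for $I'$ a set of
$y$ indices with $K_i=K$.  Over all $\lambda$, $V'$ and $K$, the exceptional
probability is $O(m2^{-y/2})$, which is negligible.  Outside the exceptional event
$\dim S\le y$, so the kernel of $M'$ has dimension at most $wy$ over $\F'$.

Now extend scalars from $\F'$ to $\ov\F$.  Call $H_I$ \emph{admissible} if the
components of each non-zero vector in the kernel of $M'+H_I\otimes1$ span $V'$,
and likewise for the transpose.  This is a Zariski open condition, because the
vectors whose components fail to span form a closed subset of projective space.

We claim that $0$ is admissible.  Suppose that $M'v=0$ and that the $v_i$ span a
non-zero proper subspace $V_1$.  The equation shows that $K_iv_i\in V_1$ for all
$i$.  By irreducibility, some frequent $K$ has $V_2=V_1\cap K^{-1}V_1\ne V_1$.
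Choose a linear form $\theta$ that vanishes on $V_2$ but not on $V_1$.  Then
$(\theta(v_i))_i$ is a non-zero vector of $S\otimes\ov\F$ that vanishes wherever
$K_i=K$.  This contradicts the injectivity of $S\to\F^{I'}$.  The same argument
applies to the transpose.

Finally, let $H_I$ be admissible with $M'+H_I\otimes1$ singular.  Take non-zero
vectors $\xi$ and $v$ in its left and right kernels.  By admissibility,
$\langle\xi_i,v_j\rangle\ne0$ for some $i,j$.  Add $x$ to the $(i,j)$ entry of
$H_I$.  For all but finitely many $x$, this lowers the dimension of the kernel and
keeps $H_I$ admissible.  Starting from $0$, we reach an invertible map in at most
$wy$ such steps.
\end{proof}

\step{VII} We drop the conditioning of Step IV, keeping (\ref{bits}).  We bound
the probability that $\det M=0$ for some choice of $K_{r'+1},\dots,K_r$.  Since
$r'>\ell$, Step I lets us take the last $u$ rows to be independent and uniform.

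Fix $M_0$ satisfying the conclusion of Lemma \ref{lem:complete}, and fix the
$c_{ii}$ and $K_i$ for $i>r'$.  Then $\det M$ is a polynomial $G$ of degree at most
$2wu\le\log^4m$ in the variables $c_{ij},c_{ji}$ with $i>r'$ and $j<i$.  We claim
that $G$ is non-zero modulo each $\lambda_\nu$.

Write the matrix $H$ of Lemma \ref{lem:complete} as $H_1H_2$, where $H_1$ is
$r'\times u$ and $H_2$ is $u\times r'$.  Let $\Omega$ be the permutation matrix of a
$u$-cycle, which has zero diagonal.  Specialize the variables so that the upper
right block is $H_1$, the lower left block is $x\Omega H_2$, and the off-diagonal
part of the lower right block is $x\Omega$.  The coefficient of $x^{wu}$ in the
result is
$$
\det\begin{pmatrix}M_0&H_1\otimes1\\ \Omega H_2\otimes1&\Omega\otimes1\end{pmatrix}
=\det(M_0+H\otimes1)\ne0,
$$
as the characteristic is $2$.  This proves the claim.

By Lemma \ref{lem:poly}, $G$ vanishes with probability at most $\exp(-\sqrt m)$.
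Summing over the $2^{w^2u}$ choices of $K_{r'+1},\dots,K_r$ gives a negligible
total.  This completes the proof of Proposition \ref{prop:det}, and with it the
proof of the Main Theorem. \qed

\begin{thebibliography}{99}

\bibitem{brumer} A.~Brumer, \emph{The average rank of elliptic curves I},
Invent. Math. \textbf{109} (1992), 445--472.

\bibitem{cfj} B.~Cha, D.~Fiorilli and F.~Jouve, \emph{Independence of the zeros
of elliptic curve $L$-functions over function fields}, Int. Math. Res. Not.
(2017).

\bibitem{cl} A.~Comeau-Lapointe, \emph{One-level density of the family of twists
of an elliptic curve over function fields}, arXiv:2012.09947.

\bibitem{dejong} A.~J.~de Jong, \emph{Counting elliptic surfaces over finite
fields}, Mosc. Math. J. \textbf{2} (2002), 281--311.

\bibitem{deligne} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES
\textbf{52} (1980), 137--252.

\bibitem{el} J.~S.~Ellenberg and A.~Landesman, \emph{Homological stability for
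generalized Hurwitz spaces and Selmer groups in quadratic twist families over
function fields}, arXiv:2310.16286.

\bibitem{fk} \'E.~Fouvry and J.~Kl\"uners, \emph{On the $4$-rank of class groups
of quadratic number fields}, Invent. Math. \textbf{167} (2007), 455--513.

\bibitem{fimr} J.~B.~Friedlander, H.~Iwaniec, B.~Mazur and K.~Rubin, \emph{The
spin of prime ideals}, Invent. Math. \textbf{193} (2013), 697--749.

\bibitem{hb1} D.~R.~Heath-Brown, \emph{The size of Selmer groups for the
congruent number problem II}, with an appendix by P.~Monsky, Invent. Math.
\textbf{118} (1994), 331--370.

\bibitem{hb2} D.~R.~Heath-Brown, \emph{The average analytic rank of elliptic
curves}, Duke Math. J. \textbf{122} (2004), 591--623.

\bibitem{katz} N.~M.~Katz, \emph{Twisted $L$-functions and monodromy}, Ann. of
Math. Studies 150, Princeton Univ. Press, 2002.

\bibitem{ks} N.~M.~Katz and P.~Sarnak, \emph{Zeroes of zeta functions and
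symmetry}, Bull. Amer. Math. Soc. \textbf{36} (1999), 1--26.

\bibitem{kowalski} E.~Kowalski, \emph{On the rank of quadratic twists of elliptic
curves over function fields}, arXiv:math/0503732.

\bibitem{kps} P.~Koymans, C.~Pagano and M.~Shusterman, \emph{Chowla's
non-vanishing conjecture over $\F_q(T)$}, arXiv:2609.11855.

\bibitem{ln} R.~Lidl and H.~Niederreiter, \emph{Finite fields}, 2nd ed.,
Cambridge Univ. Press, 1997.

\bibitem{park} S.~W.~Park, \emph{On the prime Selmer ranks of cyclic prime twist
families of elliptic curves over global function fields}, arXiv:2211.11486.

\bibitem{schneider} P.~Schneider, \emph{Zur Vermutung von Birch und
Swinnerton-Dyer \"uber globalen Funktionenk\"orpern}, Math. Ann. \textbf{260}
(1982), 495--510.

\bibitem{shen} J.~Shen, \emph{Chowla's nonvanishing conjecture over global
function fields of odd characteristic}, arXiv:2612.34089.

\bibitem{smith} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in
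degree $\ell$ twist families I}, arXiv:2207.05674.

\bibitem{tate} J.~Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and
a geometric analog}, S\'eminaire Bourbaki, Exp. 306 (1966).

\bibitem{ts} J.~Tate and I.~R.~Shafarevich, \emph{The rank of elliptic curves},
Dokl. Akad. Nauk SSSR \textbf{175} (1967), 770--773.

\bibitem{wong} S.~Wong, \emph{Moments of the rank of elliptic curves}, arXiv
preprint, March 2003.

\end{thebibliography}

\end{document}
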